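# Global stability of an undamped elastic body in a viscous fluid, and the Pompeiu property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a nonlinearly elastic body moving freely in a three-dimensional incompressible Navier–Stokes fluid. The interface moves, and there is no damping in the body or on the interface. For smooth bodies with connected boundary, apart from a special family of tori, we prove that the rest state is asymptotically stable, in a quantitative sense, if and only if the body has the Pompeiu property. In that case small smooth solutions are global, and the body converges to a rigid position faster than any power of $1/t$.

## 1. Introduction

### 1.1 The equations

The wave–heat system of Batty, Paunonen and Seifert [3] is a linear model for nonlinear elasticity coupled to the Navier–Stokes equations. We study the nonlinear problem itself.

Let $S\Subset\Omega\subset\mathbb R^3$ be bounded $C^\infty$ domains, with $\Gamma=\partial S$ connected. Let $n$ be the outer normal of $S$, and let $F=\Omega\setminus\overline S$. The body occupies $S$ and the fluid occupies $F$ in the reference configuration. The particle labelled $x$ is at $x+u(t,x)$ at time $t$. With $v=u_t$ and $a=\operatorname{cof}(I+\nabla u)$, the Lagrangian equations are

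$$
\begin{aligned}
&\rho v_t=\operatorname{div}\Sigma\ \text{ in }\mathcal D'(\Omega),\qquad u(t)\in H^1_0(\Omega),\\
&\Sigma=DW(I+\nabla u)\ \text{ in }S,\\
&\Sigma=\nu(\nabla v\,a^T+a\nabla v^T)a-qa,\qquad a:\nabla v=0\ \text{ in }F.
\end{aligned}\tag{1.1}
$$

The first line includes continuity of velocity and traction across $\Gamma$. Here $q$ is the pressure, $\nu>0$, and $\rho$ is a positive constant in each phase.

The stored energy $W$ is smooth near $SO(3)$ and satisfies $W(RG)=W(G)$ for $R\in SO(3)$, $W(I)=0$, $DW(I)=0$, and
$$D^2W(I)[G,G]=2\mu|\operatorname{sym}G|^2+\lambda(\operatorname{tr}G)^2,\qquad \mu>0,\quad 3\lambda+2\mu>0.$$
The St Venant–Kirchhoff material is an example. The energy satisfies

$$E=\tfrac12\int_\Omega\rho|v|^2+\int_SW(I+\nabla u),\qquad E'=-\tfrac\nu2\int_F|\nabla v\,a^T+a\nabla v^T|^2.\tag{1.2}$$

*Smooth* means $C^\infty$ up to the boundary in each phase, and $C^k$ norms are taken phase by phase. We write $\|\cdot\|_{m,U}$ for the $H^m(U)$ norm and $\|\cdot\|_m=\|\cdot\|_{m,S}+\|\cdot\|_{m,F}$. A function is *flat* if it vanishes to infinite order at $t=0$.

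Smooth data $(u_0,v_0)$ are *admissible* if they satisfy two conditions.

- We have $\det(I+\nabla u_0)=1$ in $F$. This persists in time, so the body keeps its natural volume.
- The usual compatibility conditions hold to all orders. That is, some smooth $(u^0,q^0)$ with these data and $u^0(t)\in H_0^1(\Omega)$ satisfies the equations in each phase and the traction condition up to flat errors.

The second condition is necessary for a smooth solution to exist. For example, all small $u_0,v_0\in C_c^\infty(S)$ are admissible.

### 1.2 Previous results

For wave–heat models, which have no pressure, polynomial decay is known in one dimension [3] and, under geometric conditions, in higher dimensions [18, 9, 1].

For the linear Stokes–Lamé system, Avalos and Triggiani [2] proved strong stability, without a rate, when an overdetermined eigenvalue problem has no solution. Disser [7] identified that problem with Schiffer's problem. Disser and Luckas [8] treated fluid convection with a fixed interface.

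For the moving interface, local existence is due to Coutand and Shkoller [6]. Small-data global results are known when damping is added in the solid or on the interface [13, 15, 16]. Even for a solid governed by $w_{tt}-\Delta w+\alpha w_t=0$, the 2026 paper [14] describes general curved domains as open, and treats them by adding a vacuum bubble to the fluid.

The only undamped global result for a moving interface and a bulk elastic solid that I know is Coutand's [5]. There the solid is a periodic slab with an almost flat interface and obeys the linear wave equation. It need not come to rest.

### 1.3 The new result

Consider the condition

**(P)** There is no $s>0$ such that $\widehat{1_S}$ vanishes on the whole sphere $|\xi|=s$.

This is equivalent to the Pompeiu property: zero is the only continuous function whose integral over every rigid copy of $S$ vanishes [4, 17]. It holds whenever $\Gamma$ is not real analytic [17], and for every non-spherical ellipsoid. It fails for balls, and according to [11] for some other convex bodies.

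Call $\Gamma$ *exceptional* if it is a torus and there is $\ell>0$ such that, for every $x\in\Gamma$, the segment $[x,x-\ell n(x)]$ lies in $\overline S$ and meets $\Gamma$ orthogonally at both ends. A round tube about a closed curve is an example.

**Theorem 1.** *Suppose $\Gamma$ is not exceptional; for instance, suppose it is not a torus. Then (P) is equivalent to the following statement.*

**(S)** *There are $N,\varepsilon_0,C$ such that all admissible data with $\varepsilon:=\|u_0\|_N+\|v_0\|_N\le\varepsilon_0$ generate a unique smooth solution of (1.1) on $[0,\infty)$, and*
$$\|u\|_{C^3_{t,x}}+\|q\|_{C^2_{t,x}}\le C\varepsilon,\qquad E(t)\le C\varepsilon^2(1+t)^{-2}.$$

*When (P) holds, $\varepsilon_0$ can be chosen so that each such solution has a smooth limit $u_\infty$, the map $x\mapsto x+u_\infty(x)$ is a rigid motion on $S$, and for all $k,j$,*
$$\|u(t)-u_\infty\|_k+\|v(t)\|_k+\|q(t)\|_{k,F}=O(t^{-j}).$$

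Since $\nabla u$ stays small, the deformation remains a homeomorphism of $\overline\Omega$. In particular, there is no contact or self-intersection. I do not prove sufficiency for exceptional tori, and I do not decide whether small solutions are global when (P) fails.

The dissipation controls the velocity and traction on $\Gamma$, except for the mean pressure. Section 2 recovers this missing function of time from (P), using Wiener's Tauberian theorem. The resulting estimate loses derivatives. Section 3 therefore bounds high derivatives uniformly in time, and Section 4 constructs local solutions. Section 5 combines decay of low norms with boundedness of high norms, in the spirit of Guo and Tice [12]. Section 6 proves necessity.

## 2. Observing the solid modulo an unknown pressure

Write $e(w)=\operatorname{sym}\nabla w$, $A_0=D^2W(I)$, $\sigma(w)=A_0\nabla w$ and $\mathcal L=\operatorname{div}\sigma$. For smooth $w(t,x)$ on $[-T,T]\times\overline S$ and smooth $c(t)$, put
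$$f=\rho w_{tt}-\mathcal Lw\ \text{ in }S,\qquad h=\sigma(w)n+cn\ \text{ on }\Gamma,$$
$$\mathfrak e=\sup_{|t|\le T}\big(\|w_t\|_{0,S}+\|e(w)\|_{0,S}\big),$$
$$\mathfrak d=\|f\|_{C^m([-T,T]\times S)}+\|(w_t,h)\|_{C^m([-T,T]\times\Gamma)}+\sup_{|t|\le T}\Big|\int_S\operatorname{div}w\Big|.$$

**Proposition 2.** *Assume (P) and that $\Gamma$ is not exceptional. For every $\theta>0$ there are $T,m,C$ such that, for all $w$ and $c$,*
$$\|w_t(0)\|_{0,S}+\|e(w(0))\|_{0,S}\le\theta\mathfrak e+C\mathfrak d.$$

We begin with a geometric alternative.

**Lemma 3.** *If $\Gamma$ is not exceptional, then one of the following holds.*

1. *Some segment with endpoints outside $\overline S$ meets $\Gamma$ orthogonally at exactly one point. Non-orthogonal intersections are allowed.*
2. *$S$ is convex, with positive curvature and constant width.*

*Proof.* Suppose 1 fails. For $x\in\Gamma$, intersect the normal line with $\overline S$, and let $[x,x-\ell(x)n(x)]$ be the component containing $x$. Orthogonal intersections of a line with $\Gamma$ are transversal. They are therefore finite in number and are endpoints of components. The far endpoint $\iota(x)$ must be orthogonal, since otherwise a slightly longer segment would satisfy 1.

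The function $\ell$ is upper semicontinuous because points just beyond $\iota(x)$ lie outside $\overline S$. It is lower semicontinuous because it is bounded away from zero and limits of orthogonal intersections are orthogonal. By transversality it is smooth. Differentiating $\iota=x-\ell n$ and using $n\circ\iota=-n$ gives $d\ell=0$. Since $\iota^2=\mathrm{id}$, the map $d\iota=I-\ell\,dn$ is invertible, so no principal curvature equals $1/\ell$.

As $\Gamma$ is not exceptional, it is not a torus, and so it has an umbilic. By connectedness, both principal curvatures are everywhere greater than $1/\ell$, or both are everywhere smaller. In the first case Hadamard's theorem gives 2.

In the second case, $(x,s)\mapsto x-sn(x)$ induces a local homeomorphism
$$\big(\Gamma\times[0,\ell]\big)\big/\big((x,s)\sim(\iota x,\ell-s)\big)\longrightarrow\overline S.$$
It maps interior to interior and is bijective on the boundary, so it is a one-sheeted covering. The image of $\{s=\ell/2\}$ is then a closed, embedded, one-sided surface in $\mathbb R^3$. This is impossible. ∎

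*Proof of Proposition 2.* After rescaling, assume $\rho=\lambda+2\mu=1$ in $S$. We increase $m$ and $T$ finitely many times, independently of $(w,c)$. By time translation, an estimate at $t=0$ holds on any given bounded interval with the same constants, after increasing $T$.

**Step 1: extension by zero.** Put $Z=1_Sw_t$ and $p=c'$. Since $\nabla1_S=-n\delta_\Gamma$, we have in $\mathbb R^3$

$$Z_{tt}-\mathcal LZ=p\nabla1_S+\mathcal F,\qquad 
\mathcal F=1_Sf_t+h_t\delta_\Gamma+\operatorname{div}\big(A_0(w_t\otimes n)\delta_\Gamma\big).\tag{2.1}$$

For each $j$, $\|\partial_t^j\mathcal F\|_{H^{-2}}=O(\mathfrak d)$.

Suppose $U(t)$ is supported in $\overline S$ and $\gamma\tau>\operatorname{diam}S$. By the strong Huygens principle, its data at time $t-\tau$ contribute nothing near $\overline S$ at time $t$ for the wave equation with speed $\gamma$. Duhamel's formula gives

$$\|U(t)\|_{H^{-2}}\le C\sup_{[t-\tau,t]}\|U_{tt}-\gamma^2\Delta U\|_{H^{-3}}.\tag{2.2}$$

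Now $(\partial_t^2-\mu\Delta)\operatorname{curl}Z=\operatorname{curl}\mathcal F$, so $\|\partial_t^j\operatorname{curl}Z\|_{H^{-2}}=O(\mathfrak d)$. Since $\mathcal L=\Delta+(1-\mu)\operatorname{curl}\operatorname{curl}$,

$$Z_{tt}-\Delta Z=p\nabla1_S+\mathcal G,\qquad\|\partial_t^j\mathcal G\|_{H^{-3}}=O(\mathfrak d).\tag{2.3}$$

Let $\psi$ be a test function supported in a unit interval. Testing (2.3) with $\psi(t)x$ gives

$$\Big|\int p\psi\Big|\le C(\mathfrak e+\mathfrak d)\|\psi\|_{C^2}.\tag{2.4}$$

For $\omega\in\mathbb S^2$, let $\alpha_\omega(r)$ be the area of $S\cap\{x\cdot\omega=-r\}$. Testing the time derivatives of (2.3) with the plane wave $\omega\psi(t-x\cdot\omega)$ gives

$$\alpha_\omega*p^{(j)}=O(\mathfrak d)\qquad\text{for each }j\ge1.\tag{2.5}$$

Here and below, weak bounds give pointwise ones by Sobolev embedding. Indeed, if $|\int H^{(j)}\psi|\le K\|\psi\|_{C^4}$ for $j\le J+6$, then $H$ is locally $O(K)$ in $C^J$.

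**Step 2: regularity of the pressure.** We claim that, for each $j$,

$$|p^{(j)}(0)|\le C_j(\mathfrak e+\mathfrak d).\tag{2.6}$$

It suffices to find a compactly supported function $g$ of bounded variation such that each derivative of $p-g*p$ is $O(\mathfrak e+\mathfrak d)$. The same then holds for $p-g^{*l}*p$, where $g^{*l}$ is the $l$-fold convolution. Since $g^{*l}\in C_c^{l-2}$, (2.4) bounds the derivatives of $g^{*l}*p$ up to order $l-4$. We treat the two cases of Lemma 3.

*Case 1.* Let $\Lambda$ be the line containing the segment, and let $x_0$ be the orthogonal intersection. Choose $\zeta\in C_c^\infty(\mathbb R^3)$ equal to $1$ near the segment. Arrange that $\operatorname{supp}\nabla\zeta$ misses $\Lambda\cap\overline S$, and that $\operatorname{supp}\zeta$ contains no other orthogonal intersection of $\Lambda$ with $\Gamma$.

Let $\chi\in C^\infty(\Gamma)$ be nonnegative, nonzero, and supported close to $x_0$. If its support is small enough, compactness gives two properties.

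- Normal lines through $\operatorname{supp}\chi$ miss $\overline S\cap\operatorname{supp}\nabla\zeta$.
- No chord from $\operatorname{supp}\chi$ to $\Gamma\cap\operatorname{supp}\zeta$ is normal at both ends. Here we use that such chords have length bounded away from zero.

The function
$$\Phi(t,y)=\int_\Gamma\chi(x)\frac{\psi(t-|x-y|)-\psi(t+|x-y|)}{|x-y|}\,dS_x$$
is a smooth solution of the wave equation, because the quotient equals $-\frac1{2\pi}\int_{\mathbb S^2}\psi'(t+\omega\cdot(y-x))\,d\omega$. Test (2.3) with $\zeta\Phi\,n(x_0)$.

The pressure term equals $-\int\psi H$, where
$$H(t)=\int_0^\infty\big(p(t+r)-p(t-r)\big)k(r)\,dr,$$
and $k(r)\,dr$ is the image under $(x,y)\mapsto|x-y|$ of the measure
$$\chi(x)\zeta(y)\,n(y)\cdot n(x_0)\,|x-y|^{-1}\,dS_x\,dS_y.$$
By the second property, this map has no critical point on the support away from the diagonal. Near the diagonal, use polar coordinates on $\Gamma$ centred at $x$. It follows that $k\in C_c^\infty([0,\infty))$ and
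$$k(0)=2\pi\int_\Gamma\chi\, n\cdot n(x_0)>0.$$

The term containing $Z$ involves only points $y\in\overline S\cap\operatorname{supp}\nabla\zeta$. For these, the first property says that $x\mapsto|x-y|$ has no critical point on $\operatorname{supp}\chi$. That term therefore has the form
$$\int\psi(t)\int_{\mathbb R}\int_Sw_t(t+r,y)\cdot b(r,y)\,dy\,dr\,dt,$$
with $b$ smooth and compactly supported in $r$. Each time derivative of the inner double integral is $O(\mathfrak e)$.

The term containing $\mathcal G$ is controlled by (2.3). Hence each derivative of $H$ is $O(\mathfrak e+\mathfrak d)$. Finally,
$$H'=-2k(0)(p-g*p),\qquad g(r)=-\frac{k'(|r|)}{2k(0)}.$$

*Case 2.* Let $\ell$ be the width, and let $K(\omega)$ be the Gauss curvature at the point with normal $\omega$. If $K$ were even, Minkowski's uniqueness theorem would make $S$ centrally symmetric. Having constant width, it would be a ball, contrary to (P). So choose $\omega$ with $K(\omega)\ne K(-\omega)$.

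By the Morse lemma, $\alpha_\omega$ is smooth on its supporting interval, which has length $\ell$. It vanishes at the ends, with slopes of absolute value $\beta_\pm=2\pi K(\pm\omega)^{-1/2}$. Thus translates of $\alpha_\omega''$ and $\alpha_{-\omega}''$ equal
$$\beta_-\delta_0+\beta_+\delta_\ell\qquad\text{and}\qquad\beta_+\delta_0+\beta_-\delta_\ell,$$
modulo compactly supported functions of bounded variation. A linear combination has the form $\delta_0-g$, and (2.5) applies. This proves (2.6).

**Step 3: the Pompeiu property.** Wiener's Tauberian theorem states that the translates of a family in $L^1(\mathbb R)$ span a dense subspace if their Fourier transforms have no common real zero. We have $\widehat{\alpha_\omega}(s)=\widehat{1_S}(-s\omega)$, so (P) is exactly this condition for the family $\{\alpha_\omega\}$.

Given $\kappa\in(0,1)$, put $\phi=\kappa^{-1}1_{[0,\kappa]}$. Choose a finite linear combination $\alpha$ of translates of the $\alpha_\omega$ with $\|\phi-\alpha\|_{L^1}\le\kappa$. Write
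$$p^{(j)}=(p^{(j)}-\phi*p^{(j)})+(\phi-\alpha)*p^{(j)}+\alpha*p^{(j)}.$$
By (2.5) and (2.6),
$$|p^{(j)}|\le C\kappa\mathfrak e+O(\mathfrak d),\qquad1\le j\le4,$$
on any given bounded interval. The constant $C$ is independent of $\kappa$.

**Step 4: conclusion.** Let $\beta$ denote any bound of the form $C\kappa\mathfrak e+O(\mathfrak d)$ with $C$ independent of $\kappa$. By (2.2) and (2.3), $\|\partial_t^jZ(0)\|_{H^{-2}}\le\beta$ for $1\le j\le4$. Ellipticity of $\mathcal L$ in (2.1) then gives
$$\|w_{tt}(0)\|_{0,S}+\|w_{ttt}(0)\|_{0,S}\le\beta.$$
The Dirichlet estimate for $\mathcal Lw_t=w_{ttt}-f_t$ gives $\|w_t(0)\|_{1,S}\le\beta$. Also, at $t=0$,
$$\Big|\int_S\sigma(w):\nabla\varphi+c\int_S\operatorname{div}\varphi\Big|\le\beta\|\varphi\|_{1,S}.$$
Taking $\varphi=x$ gives $|c|\lesssim\|e(w)\|_{0,S}+\beta$. Taking for $\varphi$ the function $w$ minus a suitable infinitesimal rigid motion, Korn's inequality gives
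$$\|e(w)\|_{0,S}^2\lesssim|c|\mathfrak d+\beta\|e(w)\|_{0,S}.$$
Thus $\|e(w(0))\|_{0,S}\le\beta$. Choose $\kappa$ small. ∎

## 3. Higher derivatives

One estimate will serve for both the local and the global theory. As in [6], we differentiate in time and recover spatial derivatives by ellipticity.

Let $\bar u$ be smooth with $\|\nabla\bar u\|_\infty\le\delta$. The small constant $\delta$ will not depend on the number of derivatives. Put
$$A=D^2W(I+\nabla\bar u),\qquad a=\operatorname{cof}(I+\nabla\bar u),\qquad BG=\nu(Ga^T+aG^T)a,$$
and let $B_0$ be the value of $B$ at $\bar u=0$. Consider the linear system

$$
\begin{aligned}
&\rho v_t=\operatorname{div}\Sigma\ \text{ in }\mathcal D'(\Omega),\qquad v=u_t,\qquad u(t)\in H_0^1(\Omega),\\
&\Sigma_t=A\nabla v\ \text{ in }S,\\
&\Sigma=B\nabla v-qa,\qquad a:\nabla v=0\ \text{ in }F.
\end{aligned}\tag{3.1}
$$

A solution of (1.1) solves (3.1) with $\bar u=u$.

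The map $\varphi\mapsto(\operatorname{div}\varphi)|_F$ takes $H^1_0(\Omega)$ onto $L^2(F)$: extend the desired divergence to $S$ so that its mean is zero. By perturbation, the same holds for $\varphi\mapsto (a:\nabla\varphi)|_F$. This controls the whole pressure, including its mean.

**Lemma 4.** *Let $w$ be smooth on $\overline S$, and let $z,\pi$ be smooth on $\overline F$ with $z=0$ on $\partial\Omega$. Let $\Sigma,f$ be smooth with $\operatorname{div}\Sigma=f$ in $\mathcal D'(\Omega)$. For $m\ge0$, omitting norms of index $-1$, put*
$$Q_m=\|w\|_{m+1,S}+\|z\|_{m+1,F}+\|\pi\|_{m,F}+\|\Sigma\|_m,$$
$$
\begin{aligned}
R_m={}&\|f\|_{\max(m-1,0)}+\|\Sigma\|_{m-1}+\|\pi\|_{m-1,F}+\|w\|_{m,S}+\|z\|_{m,F}\\
&+\sum_{|\alpha|=m}\Big(\|\partial^\alpha\Sigma-A\nabla\partial^\alpha w\|_{0,S}+\|\partial^\alpha\Sigma-B\nabla\partial^\alpha z+a\partial^\alpha\pi\|_{0,F}+\|a:\nabla\partial^\alpha z\|_{0,F}\Big).
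\end{aligned}
$$

(i) *We have $Q_m\le C_m\big(\|w\|_{H^{m+1/2}(\Gamma)}+R_m\big)$.*

(ii) *If the functions depend on time and $w_t=z$ on $\Gamma$, then*
$$Q_m(t)\le C_m\Big(\|w(0)\|_{m+1,S}+\sup_{[0,t]}R_m\Big),$$
*with $C_m$ independent of $t$.*

*Proof.* Fix finitely many $C^\infty(\overline\Omega)$ vector fields that span the tangent planes along $\Gamma\cup\partial\Omega$ and span $\mathbb R^3$ elsewhere. Let $\mathcal T$ be a product of $m$ of them.

For each such field $Z$, integration by parts gives an operator $Z^\sharp=Z+(\text{order }0)$ with $\int Z^\sharp\Sigma:\nabla\varphi=-\int\Sigma:\nabla Z\varphi$ for $\varphi\in C_c^\infty(\Omega)$. Iterate this, use $\operatorname{div}\Sigma=f$, and move all but one of the fields back onto $f$. We obtain
$$\Big|\int_\Omega\mathcal T\Sigma:\nabla\varphi\Big|\le C_mR_m\|\varphi\|_1,\qquad\varphi\in H_0^1(\Omega).$$

Put $(y,z',\pi')=\mathcal T(w,z,\pi)$ and $Q=\|y\|_{1,S}+\|z'\|_{1,F}+\|\pi'\|_{0,F}$. Then

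$$\int_SA_0\nabla y:\nabla\varphi+\int_F(B_0\nabla z'-\pi'I):\nabla\varphi=l(\varphi),\qquad\operatorname{div}z'=g,\tag{3.2}$$

where $\|l\|_{H^{-1}(\Omega)}+\|g\|_{0,F}\le C\delta Q+C_mR_m$, and $C$ is independent of $m$. Apply the $H^1$ Dirichlet estimate in $S$, and then the $H^1$ estimate for the Stokes system with prescribed traction on $\Gamma$. For small $\delta$ this gives

$$Q\le C\|y\|_{H^{1/2}(\Gamma)}+C_mR_m.\tag{3.3}$$

Normal derivatives are recovered pointwise. Let $\mathbf n$ extend the unit normal near $\Gamma\cup\partial\Omega$. Express the $m$-th derivatives of $\nabla w,\nabla z,\pi$ in an adapted frame, and induct on the number of normal directions. At each step, the $(m-1)$-th derivatives of $\operatorname{div}\Sigma=f$, together with the quantities $a:\nabla\partial^\alpha z$, give linear systems for the new components. Their matrices are
$$\xi\mapsto A(\xi\otimes\mathbf n)\mathbf n,\qquad(\xi,s)\mapsto\big(B(\xi\otimes\mathbf n)\mathbf n-s\,a\mathbf n,\ \xi\cdot a\mathbf n\big).$$
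These are $O(\delta)$ perturbations of invertible matrices. The right sides consist of components already estimated and terms in $R_m$. Therefore

$$Q_m\le C_m\Big(\sum_{\mathcal T}\|\mathcal Tw\|_{H^{1/2}(\Gamma)}+R_m\Big),\tag{3.4}$$

which proves (i).

For (ii) we use a Stokes extension, as does Coutand [5] in the flat case. Among the extensions of $y$ in $H^1_0(\Omega)$ with constant divergence in $F$, let $Hy$ minimise
$$\mathcal N(y)=\int_FB_0\nabla Hy:\nabla Hy.$$
Then $Hy|_F$ depends linearly on $y|_\Gamma$, $\mathcal N(y)\simeq\|y\|_{H^{1/2}(\Gamma)}^2$, and $|\operatorname{div}Hy|\lesssim\|y\|_{L^2(\Gamma)}$ in $F$.

Since $y_t=z'$ on $\Gamma$, the field $z'-Hy_t$ lies in $H^1_0(F)$. Its divergence is $g$ minus its mean. It is therefore within $C\|g\|_{0,F}$ of a divergence-free field in $H_0^1(F)$, and such fields are $B_0$-orthogonal to $Hy$. Taking $\varphi=Hy$ in (3.2) gives
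$$\tfrac12\tfrac d{dt}\mathcal N(y)+\int_SA_0\nabla y:\nabla y\le(C\delta Q+C_mR_m)\|y\|_{1,S}+CQ\|y\|_{L^2(\Gamma)}.$$
Use (3.3), Korn's inequality, $\|y\|_{L^2(\Gamma)}^2\lesssim\|y\|_{0,S}\|y\|_{1,S}$, and $\|y\|_{0,S}\le C_mR_m$. For some $c>0$ we get
$$\tfrac d{dt}\mathcal N(y)+c\,\mathcal N(y)\le C_mR_m^2.$$
Together with (3.4), this proves (ii). ∎

For a smooth solution of (3.1) and $k\ge0$, define
$$X_k=\|\partial_t^ku\|_{1,S}+\|\partial_t^kv\|_0+\sum_{j<k}\Big(\|\partial_t^ju\|_{k+1-j,S}+\|\partial_t^jv\|_{k+1-j,F}+\|\partial_t^jq\|_{k-j,F}+\|\partial_t^j\Sigma\|_{k-j}\Big),$$
$$Y_k=\|u\|_{k+1,F},\qquad D_k=\|\partial_t^kv\|_{1,F},\qquad\mathcal X_k(t)^2=\sup_{[0,t]}X_k^2+\int_0^tD_k^2.$$
A bar denotes the same quantity for $\bar u$ and $\bar v=\bar u_t$, with the terms in $q$ and $\Sigma$ omitted. A tilde denotes the sum of the barred and unbarred quantities. From the definitions and interpolation,

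$$X_{k-1}\le X_k,\qquad|X_{k-1}'|+|Y_k'|\lesssim X_k,\qquad D_{k-1}^2\lesssim X_{k-1}X_k.\tag{3.5}$$

With $\beta$ a space-time multi-index and $\alpha$ a spatial one, put
$$L_k=\sum_{|\beta|\le k/2}\|\partial^\beta(\nabla v,\nabla\bar v,q)\|_\infty,\qquad M_k=L_k+\sum_{|\beta|\le k/2}\|\partial^\beta\nabla\bar u\|_\infty,$$
$$r_k=\sum_{|\alpha|\le k}\|\partial^\alpha\Sigma-A\nabla\partial^\alpha u\|_{0,S}.$$

**Proposition 5.** *For $k\ge1$,*

$$\mathcal X_k(t)^2\le\tfrac14\bar{\mathcal X}_k(t)^2+C\Big(\tilde X_k(0)^2+\sup_{[0,t]}\big(\tilde X_{k-1}+r_k+L_k\bar Y_k\big)^2+\int_0^tL_k\tilde X_k^2\Big).\tag{3.6}$$

*Moreover $|r_k'|\le C\tilde X_k$, and $r_k\le CX_{k-1}$ for solutions of (1.1). The constants depend on $k$ and $\sup_{[0,t]}M_k$, but not otherwise on $t$.*

*Proof.* Each commutator below is a sum of products of derivatives of $\nabla\bar u$, $\nabla v$ and $q$, multiplied by smooth functions of $\nabla\bar u$. We place a factor of highest order in $L^2$. The other factors are bounded by $M_k$, and by $L_k$ if they involve $v$, $\bar v$ or $q$.

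The assertions about $r_k$ follow in this way from
$$\partial_t(\partial^\alpha\Sigma-A\nabla\partial^\alpha u)=[\partial^\alpha,A]\nabla v-A_t\nabla\partial^\alpha u$$
and, for (1.1), from the chain rule.

**Time derivatives.** Write
$$\partial_t^k\Sigma=A\nabla\partial_t^ku+P_k\ \text{ in }S,$$
$$\partial_t^k\Sigma=B\nabla\partial_t^kv-a\partial_t^kq+G_k,\qquad a:\nabla\partial_t^kv=-g_k\ \text{ in }F.$$
Every term in $P_k,G_k,g_k$ contains at least two factors among $\nabla\partial_t^jv$, $\nabla\partial_t^j\bar v$ and $\partial_t^jq$. Here $j\le k-2$ in $P_k$, and $j\le k-1$ in $G_k$ and $g_k$. Only $G_k$ contains the pressure. Hence, in $L^2$,
$$\|P_k\|+\|g_k\|\lesssim(\tilde X_{k-1}\tilde X_k)^{1/2},$$
$$\|\partial_tP_k\|+\|G_k\|\lesssim L_k\tilde X_k,\qquad\|\partial_tg_k\|\lesssim L_k(\tilde X_k+\tilde D_k).$$

Apply $\partial_t^k$ to the momentum equation and test with $\partial_t^kv$. This gives
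$$
\begin{aligned}
&\frac d{dt}\Big[\tfrac12\int_\Omega\rho|\partial_t^kv|^2+\int_S\big(\tfrac12A\nabla\partial_t^ku+P_k\big):\nabla\partial_t^ku+\int_Fg_k\partial_t^{k-1}q\Big]+\int_FB\nabla\partial_t^kv:\nabla\partial_t^kv\\
&\quad=\int_S\big(\tfrac12A_t\nabla\partial_t^ku+\partial_tP_k\big):\nabla\partial_t^ku-\int_FG_k:\nabla\partial_t^kv+\int_F\partial_tg_k\,\partial_t^{k-1}q.
\end{aligned}
$$
Let $\mathcal E=\|\partial_t^ku\|_{1,S}+\|\partial_t^kv\|_0$. By Korn's inequality and $\|\partial_t^ku\|_{0,S}\le X_{k-1}$,

$$\mathcal E(t)^2+\int_0^tD_k^2\lesssim\tilde X_k(0)^2+\tilde X_{k-1}(t)^{1/2}\tilde X_k(t)^{3/2}+\int_0^tL_k\tilde X_k(\tilde X_k+\tilde D_k).\tag{3.7}$$

**Space derivatives.** Put $J=\mathcal E+\tilde X_{k-1}+r_k+L_k\bar Y_k$. We apply Lemma 4 to $\partial_t^j(u,v,q,\Sigma)$, with $f=\rho\partial_t^{j+1}v$.

First take $j=k-1$ and $m=0$. The remainders are $P_{k-1},G_{k-1},g_{k-1}$, or are bounded by $r_1$ if $k=1$. So $Q_0\lesssim J$. Consequently all space-time derivatives of order at most $k-1$ of $\Sigma$, $q$ and $\nabla v|_F$ are $O(J)$ in $L^2$.

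Now take $0\le j\le k-1$ and $m=k-j$. The solid remainder is bounded by $r_k$ if $j=0$, and by $C\tilde X_{k-1}$ otherwise. In a fluid remainder, the highest-order factor is one of the following.

- A derivative of $\nabla v$ or $q$ of order at most $k-1$. This is $O(J)$.
- A derivative of $\nabla\bar u$ of order at most $k$, containing between $1$ and $k-1$ time derivatives. This is $O(\bar X_{k-1})$.
- A purely spatial derivative of $\nabla\bar u$. This is $O(\bar Y_k)$, and it is accompanied by a factor bounded by $L_k$.

Thus $R_{k-j}\lesssim J+\|\partial_t^{j+2}u\|_{k-j-1,S}$. The last term is at most $\mathcal E$ if $j\ge k-2$. Otherwise it is controlled by the estimate with $j+2$ in place of $j$.

For $j=k-1,\dots,1$, use Lemma 4(i) and
$$\|\partial_t^ju\|_{H^{k-j+1/2}(\Gamma)}\lesssim\|\partial_t^{j-1}v\|_{k-j+1,F}\le X_{k-1}.$$
For $j=0$, use Lemma 4(ii). We obtain
$$X_k(t)\lesssim X_k(0)+\sup_{[0,t]}J.$$
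Inserting (3.7), and using Young's inequality and $L_k^2\le M_kL_k$, proves (3.6). ∎

## 4. Local smooth solutions

**Proposition 6.** *Admissible data with $\|\nabla u_0\|_\infty<\delta$ generate a smooth solution of (1.1) on some interval $[0,T]$, with $(u-u^0,q-q^0)$ flat. A smooth solution is unique for as long as $\|\nabla u\|_\infty<\delta$.*

*Proof.* **The linear problem.** Let $\bar u-u^0$ be flat. We solve (3.1) with $\Sigma(0)=DW(I+\nabla u_0)$ in $S$. After subtracting $(u_t^0,q^0)$, we need flat $z,\pi$ such that $a:\nabla z=g$ in $F$ and
$$\int_\Omega\rho z_t\cdot\varphi+\int_S\Big(\int_0^tA\nabla z\Big):\nabla\varphi+\int_F(B\nabla z-\pi a):\nabla\varphi=\int_\Omega f\cdot\varphi+\int_\Gamma h\cdot\varphi$$
for all $\varphi\in H^1_0(\Omega)$. The sources $f,g,h$ are smooth and flat.

Extend $a^{-T}|_F$ to an invertible matrix field $\Theta$ that is $C^\infty$ on all of $\overline\Omega$. Piola's identity gives $a:\nabla(\Theta\varphi)=\operatorname{div}\varphi$ in $F$. By solving a divergence equation, we may therefore assume $g=0$.

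Let $V=\{\varphi\in H_0^1(\Omega):\operatorname{div}\varphi=0\text{ in }F\}$. Put $z=\Theta y_t$ with $y(t)\in V$, test with $\Theta\varphi$, and integrate the memory term by parts. The equation becomes
$$\mathsf m(y_{tt},\varphi)+\mathsf b(y_t,\varphi)+\mathsf c(y,\varphi)+\int_0^t\mathsf d(t,s;y(s),\varphi)\,ds=l(\varphi),\qquad\varphi\in V.$$
All forms are smooth in time, $l$ is flat, $\mathsf d$ is bounded on $V$, and
$$\mathsf m(y,\varphi)=\int_\Omega\rho\,\Theta y\cdot\Theta\varphi,\qquad\mathsf c(y,\varphi)=\int_SA\nabla(\Theta y):\nabla(\Theta\varphi),$$
$$\mathsf b(y,\varphi)=\int_\Omega\rho\,\Theta_ty\cdot\Theta\varphi+\int_FB\nabla(\Theta y):\nabla(\Theta\varphi).$$

Galerkin approximations with zero data are flat. Differentiate their equation $k$ times and test with $\partial_t^{k+1}y$. Integrate by parts in time in the terms containing $\mathsf d$ or a derivative of $\mathsf c$. Korn's and Gronwall's inequalities then bound, by induction on $k$,
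$$\sup_t\big(\|\partial_t^{k+1}y\|_0^2+\|\partial_t^ky\|_1^2\big)+\int\|\partial_t^{k+1}y\|_{1,F}^2.$$
The limit gives a flat $z\in C_t^\infty H^1_0$. Surjectivity of the constraint map gives a flat $\pi\in C_t^\infty L^2(F)$.

For spatial regularity, suppose $z\in C_t^\infty H^m$ in both phases, with $m\ge1$. In $S$ we have $\operatorname{div}(A\nabla z)=\rho z_{tt}-f_t$. Let $\Lambda_S(t)$ be the Dirichlet-to-traction map for this operator. Let $\Lambda_F(t)$ be the traction-to-Dirichlet map on $\Gamma$ for the Stokes system with coefficients $B,a$ and zero velocity on $\partial\Omega$. Then
$$z(t)|_\Gamma=\int_0^t\Lambda_F(t)\Lambda_S(s)\,z(s)|_\Gamma\,ds+h_1(t),\qquad h_1\in C_t^\infty H^{m+3/2}(\Gamma).$$
By elliptic regularity, the kernel is bounded on every $H^{j+1/2}(\Gamma)$, $j\ge0$, and is smooth in $(t,s)$. This Volterra equation is uniquely solvable in each such space. Hence $z|_\Gamma\in C_t^\infty H^{m+3/2}$, and $z\in C_t^\infty H^{m+2}$ in both phases. Thus $z$ and $\pi$ are smooth.

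**Iteration.** Let $u^{i+1}$ solve the linear problem with $\bar u=u^i$. Let $U_k^i=\mathcal X_k^2+\sup_{[0,t]}Y_k^2$ for the $i$-th iterate, omitting $q$ and $\Sigma$ when $i=0$. For $t\le1$, Proposition 5 and (3.5) give
$$U_k^{i+1}(t)\le\tfrac12U_k^i(t)+C\Big(1+\int_0^t(U_k^i+U_k^{i+1})\Big).$$
The constant depends only on $k$, the data and a bound for $M_k$. Take the maximum over finitely many consecutive iterates, starting at $i=0$, and apply Gronwall's inequality. This bounds them uniformly, as long as $M_k$ is uniformly bounded.

The initial values of $M_{10}$ and $\|\nabla u^{i+1}\|_\infty$ do not depend on $i$. By Sobolev embedding, these quantities change by at most $C\int_0^t(U_{10}^i+U_{10}^{i+1})^{1/2}$. Induction on $i$ and continuity therefore give a time $T>0$ on which $U_{10}^i$ is uniformly bounded and $\|\nabla u^i\|_\infty<\delta$.

For $k>10$ we have $M_k\lesssim\tilde X_{k-1}+\bar Y_{k-1}$. Induction on $k$ now bounds all derivatives on the same interval.

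**Convergence and uniqueness.** Let primes denote differences of two linear solutions with the same data and with coefficients from $\bar u_1,\bar u_2$. Using the coefficients of the first solution,
$$\Sigma'=A\nabla u'+P\ \text{ in }S,\qquad\Sigma'=B\nabla v'-q'a+G,\quad a:\nabla v'=g\ \text{ in }F.$$
Here $P(0)=0$ and
$$|P_t|\lesssim|\nabla u'|+|\nabla\bar u'|,\qquad |G|+|g|\lesssim|\nabla\bar u'|,\qquad |g_t|\lesssim|\nabla\bar u'|+|\nabla\bar v'|.$$
Using $\Theta$ and a fixed right inverse of the divergence, choose $b\in H_0^1(\Omega)$ with $a:\nabla b=g$ in $F$ and
$$\|b\|_1\lesssim\|\bar u'\|_{1,F},\qquad\|b_t\|_1\lesssim\|\bar u'\|_{1,F}+\|\bar v'\|_{1,F}.$$
Testing with $v'-b$ eliminates $q'$. Integrate $\rho v_t'\cdot b$ and $P:\nabla v'$ by parts in time. With
$$[u]^2=\sup_{[0,T]}\big(\|v\|_0^2+\|u\|_1^2\big)+\int_0^T\|v\|_{1,F}^2,$$
and using $\|\bar u'\|_{1,F}\le T^{1/2}[\bar u']$, we obtain
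$$[u']^2\le CT^{1/2}\big([u']^2+[\bar u']^2\big).$$
For small $T$ the iteration contracts. The uniform bounds give convergence of $u^i$ in $C^\infty$, and of $q^i$ along a subsequence. The limit solves (1.1). The same estimate gives uniqueness of $u$, and the equation then determines $q$. ∎

## 5. Proof that (P) implies stability

From now on $\bar u=u$. We use the rigidity theorem of Friesecke, James and Müller [10]: for each $\varphi\in H^1(S;\mathbb R^3)$ there is $R\in SO(3)$ with
$$\|\nabla\varphi-R\|_{0,S}\le C\|\operatorname{dist}(\nabla\varphi,SO(3))\|_{0,S}.$$
Near $SO(3)$, our hypotheses also give

$$W\simeq\operatorname{dist}^2(\cdot,SO(3)),\qquad|DW|^2\lesssim W,\qquad\operatorname{dist}(I+G,SO(3))=|\operatorname{sym}G|+O(|G|^2).\tag{5.1}$$

**Lemma 7.** *Under the hypotheses of Proposition 2, there are integers $m_1,K$ and a number $\eta_0>0$ with the following property. Suppose a smooth solution with admissible data satisfies*

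$$X_K\le\eta,\qquad M_K\le\eta^{1/2}\tag{5.2}$$

*on $[0,T]$, where $\eta\le\eta_0$. For $k\ge K$ put $b_k=\sup_{[0,T]}X_k$ and $\gamma_k=\frac12(k/m_1-1)$. Then $\gamma_k\ge9$, and*
$$E(t)^{1/2}\le C_kb_k(1+t)^{-\gamma_k},\qquad L_{k+1}(t)\le C_kb_k(1+t)^{-\gamma_k/3}.$$
*The constants are independent of $T$ and $\eta$.*

*Proof.* Let $T_0,m$ be given by Proposition 2, for a value of $\theta$ specified below that depends only on $W$ and $\rho$. Put $m_1=m+5$ and $K=20m_1$. If $T\le 2T_0+1$, the conclusions follow from Sobolev embedding, so assume otherwise.

Consider $\mathcal I=[t_0,t_0+2T_0]\subset[0,T]$, with midpoint $t_*$. Put
$$e_0=E(t_0)^{1/2}\lesssim\eta,\qquad\vartheta=\|v\|_{C^{m+2}(\mathcal I\times F)}.$$
By rigidity there are $R\in SO(3)$ and $b\in\mathbb R^3$ such that
$$w=R^T(x+u-b)-x$$
satisfies $\|w(t_0)\|_{1,S}\lesssim e_0$. Since $(R-I)x+b=u-Rw$, we have $|R-I|+|b|\lesssim\eta$. Hence $\|w\|_{H^K(\mathcal I\times S)}\lesssim\eta$.

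Since $w_t=R^Tv$ and $E$ decreases, $\|w\|_{L^2(\mathcal I\times S)}\lesssim e_0$. Interpolation gives

$$\|w\|_{C^{m+2}(\mathcal I\times S)}^2\lesssim\|w\|_{H^{m_1}(\mathcal I\times S)}^2\lesssim\eta e_0.\tag{5.3}$$

This is what allows quadratic errors to be absorbed despite the loss of derivatives.

Let $c(t)$ be the mean of $q$ over $F$. The equation $a\nabla q=\operatorname{div}(B\nabla v)-\rho v_t$ gives $\|q-c\|_{C^m(\mathcal I\times F)}\lesssim\vartheta$. By frame indifference, $\rho w_{tt}=\operatorname{div}DW(I+\nabla w)$ in $S$.

The vector $an$ involves only tangential derivatives of the deformation, so it is continuous across $\Gamma$. The traction condition therefore reads
$$DW(I+\nabla w)n=-c\operatorname{cof}(I+\nabla w)n+O_{C^m}(\vartheta).$$
This first gives $\|c\|_{C^m}\lesssim\|w\|_{C^{m+1}}+\vartheta$. It then gives, by (5.3),
$$\|\sigma(w)n+cn\|_{C^m(\mathcal I\times\Gamma)}\lesssim\vartheta+\eta e_0.$$
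Conservation of volume gives $\int_S\det(I+\nabla w)=|S|$, so $\int_S\operatorname{div}w=O(\eta e_0)$. The interior error $\rho w_{tt}-\mathcal Lw$ is also quadratic. Thus the quantity $\mathfrak d$ of Proposition 2, on $\mathcal I$, satisfies
$$\mathfrak d\lesssim\vartheta+\eta e_0.$$

By (5.1) and (5.3), there is $C_0$ depending only on $W$ and $\rho$ such that
$$\mathfrak e\le C_0e_0+C\eta e_0,$$
$$E(t_*)^{1/2}\le C_0\big(\|w_t(t_*)\|_{0,S}+\|e(w(t_*))\|_{0,S}\big)+C(\vartheta+\eta e_0).$$
Take $\theta=1/(2C_0^2)$. By (1.2), $e_0\le E(t_*)^{1/2}+C\vartheta$. Proposition 2 therefore yields
$$e_0\le\tfrac12e_0+C\eta e_0+C\vartheta.$$
For small $\eta_0$, we conclude by interpolation that
$$e_0\lesssim\vartheta\lesssim\|v\|_{L^2(\mathcal I\times F)}^{1-m_1/k}\,b_k^{m_1/k}.$$

By (1.2) and Korn's inequality, $\|v\|_{L^2(\mathcal I\times F)}^2\lesssim E(t_0)-E(t_0+2T_0)$. Thus the bounded sequence $x_i=E(2iT_0)/b_k^2$ satisfies
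$$x_i^{k/(k-m_1)}\le C_k(x_i-x_{i+1}).$$
By convexity, $x_i^{-m_1/(k-m_1)}$ increases by at least a fixed positive amount at each step. This proves the bound for $E$.

For the pressure, test the momentum equation with a field $\varphi$ satisfying $a:\nabla\varphi=q$ in $F$. This gives
$$\|q\|_{0,F}\lesssim\|v_t\|_0+\|v\|_{1,F}+E^{1/2}.$$
On a unit time interval near $t$, the space-time $H^k$ norms of $v$ and the $H^{k-1}$ norm of $q$ are $O(b_k)$. By interpolation, the $L^2$ norms of $v$ and $q$ there are $O\big(b_k(1+t)^{-\gamma_k(1-1/k)}\big)$.

The quantity $L_{k+1}$ is controlled by their space-time $H^{k/2+5}$ norms. A second interpolation proves the last assertion, since for $k\ge K$,
$$\Big(1-\frac1k\Big)\Big(1-\frac{k/2+5}{k-1}\Big)\ge\frac13.\qquad∎$$

**Initial size.** The equations determine all time derivatives at $t=0$ recursively. In the solid this is immediate.

In the fluid, apply $\partial_t^{j+1}$ to $\operatorname{div}(a^Tv)=0$ and substitute the momentum equation. This gives a scalar elliptic problem for $\partial_t^jq(0)$ with operator $\operatorname{div}(a^Ta\nabla\,\cdot)$. The traction condition supplies Dirichlet data on $\Gamma$, and $\partial_t^{j+1}v=0$ supplies conormal data on $\partial\Omega$. The momentum equation then gives $\partial_t^{j+1}v(0)$.

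Each step loses finitely many derivatives. Hence, for some $N$ and all small $\varepsilon$,
$$X_K(0)+Y_K(0)+M_K(0)\le C\varepsilon.$$

**The bootstrap.** We may assume $\varepsilon>0$. Put $\eta=C_1\varepsilon$, with $C_1$ large. Let $T^*>0$ be the supremum of the times up to which a smooth solution exists and satisfies (5.2). The implicit constants below are independent of $C_1$.

On $[0,T^*)$, Lemma 7 and integration in time give
$$L_K\lesssim\eta(1+t)^{-3},\qquad M_K\lesssim\eta,\qquad Y_K\lesssim\eta(1+t).$$
Thus $L_KY_K\lesssim\eta^2$, although $Y_K$ is allowed to grow.

Also $E^{1/2}\lesssim\min(\varepsilon,\eta(1+t)^{-3})$, so $\int_0^{T^*}E^{1/2}\lesssim(\varepsilon\eta)^{1/2}$. By rigidity, $u|_S$ is within $CE^{1/2}$ of an affine function in $H^1(S)$. Therefore
$$X_0\lesssim E^{1/2}+\|u\|_{0,S}\lesssim\varepsilon+\int_0^tE^{1/2}\lesssim\varepsilon+(\varepsilon\eta)^{1/2}.$$
For $1\le k\le K$, Proposition 5 gives
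$$\sup X_k^2\lesssim\varepsilon^2+\sup X_{k-1}^2+\eta^3.$$
Hence
$$\sup X_K^2\le C(\varepsilon^2+\varepsilon\eta+\eta^3).$$
Choose $C_1$ large, and then $\varepsilon_0$ small. Both bounds in (5.2) then improve by a factor of two.

**All derivatives.** Let $k>K$, and suppose $X_{k-1}$ is bounded on $[0,T^*)$. Lemma 7 gives $L_k\le C(1+t)^{-3}$, so $M_k$ is bounded. Constants may now depend on higher norms of the data. By (3.5) and Cauchy–Schwarz,
$$(L_kY_k)(t)^2\le C+C\int_0^t(1+s)^{-5}X_k(s)^2\,ds.$$
Proposition 5 therefore gives
$$\mathcal X_k(t)^2\le C+C\int_0^t(1+s)^{-3}\mathcal X_k(s)^2\,ds.$$
By Gronwall's inequality, $X_k$ is bounded. No further smallness is needed.

If $T^*$ were finite, the solution would extend smoothly to $t=T^*$ and have admissible data there. Proposition 6 and the improved bounds would continue it beyond $T^*$, still satisfying (5.2). Hence $T^*=\infty$. The bounds for $M_K$ and $E$ give (S).

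Since every $b_k$ is finite and $\gamma_k\to\infty$, Lemma 7 shows that every derivative of $v$ and $q$ decays faster than any power of $1/t$. Integrating $v$ gives $u_\infty$ and the stated convergence. Finally, $E\to0$ and rigidity imply that $I+\nabla u_\infty$ is a constant rotation on $S$. ∎

## 6. Necessity of (P)

This part does not use the assumption that $\Gamma$ is not exceptional.

Suppose $\widehat{1_S}=0$ on $|\xi|=s>0$. The outgoing solution of $(\Delta+s^2)\psi=1_S$ then has zero far field. By Rellich's lemma and unique continuation, it vanishes on the connected set $\mathbb R^3\setminus\overline S$. Take its real part. Since $\psi\in H^2(\mathbb R^3)$, elliptic regularity gives $\psi\in C^\infty(\overline S)$, with $\nabla\psi=0$ and $\nabla^2\psi=n\otimes n$ on $\Gamma$.

Put $\gamma^2=(\lambda+2\mu)/\rho|_S$ and
$$w=\cos(\gamma st)\nabla\psi,\qquad c=-(\lambda+2\mu)\cos(\gamma st).$$
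Then $\rho w_{tt}=\mathcal Lw$ in $S$, while $w=0$ and $\sigma(w)n=-cn$ on $\Gamma$. With the fluid at rest and pressure $c(t)$, this solves the linearisation of (1.1) and has constant positive energy. It is the pressure wave of [2, 7].

We construct admissible nonlinear data tangent to this wave. For small $\tau$, prescribe on $\mathbb R\times\Gamma$ the Cauchy data
$$U=0,\qquad DW(I+\nabla U)n=-\tau cn.$$
The matrix $\xi\mapsto A_0(\xi\otimes n)n$ is invertible. The implicit function theorem therefore determines $\partial_nU$, and the equation $\rho U_{tt}=\operatorname{div}DW(I+\nabla U)$ formally determines all higher normal derivatives. They depend smoothly on $\tau$ and agree to first order with those of $\tau w$.

By Borel's lemma there is a smooth family $U^\tau=\tau w+O(\tau^2)$ that has these Cauchy data and satisfies the equation to infinite order on $\mathbb R\times\Gamma$. Take $(U^\tau(0),U_t^\tau(0))$ as data in $S$, and zero in $F$.

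The time derivatives computed from the solid equation at $t=0$ agree with those of $U^\tau$ to infinite order on $\Gamma$. Applying Borel's lemma in time, with the fluid at rest and $q^0=\tau c$, shows that these data are admissible. Their size is $O(\tau)$ in every Sobolev norm.

Suppose (S) holds, and let $(u^\tau,q^\tau)$ be the corresponding solutions. Along a sequence $\tau\to0$, the functions $\tau^{-1}(u^\tau,q^\tau)$ converge in $C^2\times C^1$ on bounded time intervals. The limit solves the linearised system with the data of the pressure wave. By the linear energy identity, it is that wave.

Thus, for every $t$, $\tau^{-2}E(t)$ tends to the same positive constant. For large $t$ this contradicts $E(t)\le C\tau^2(1+t)^{-2}$. Hence (S) fails, and Theorem 1 is proved. ∎
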